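# Collapse of simply connected manifolds in dimensions five, six and seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** Paternain and Petean have asked whether every closed simply connected manifold of dimension $n\ge5$ carries an F-structure, and whether the structure can be polarized when $n$ is odd. They answered the first question for $n=5$. We answer it for $n=6$ and $n=7$. Consequently every closed simply connected manifold of these dimensions has minimal entropy zero and collapses with sectional curvature bounded below. We also answer the second question for $n=5$, and for $7$-manifolds with torsion-free second homology. All of these therefore have minimal volume zero. The main step is a surgery theorem in codimension $\ge 3$ for manifolds with a circle action, in which the surgery is not required to be equivariant.

## Contents

Introduction

1. The problem of Paternain and Petean
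2. Constructions of T-structures
3. Dimensions six and seven
4. Polarized structures

## Introduction

Manifolds and group actions in this note are smooth, and $M$ always denotes a closed connected manifold of dimension $n$. We are concerned with the following

**Question.** If $M$ is simply connected, does it have metrics of arbitrarily small volume with sectional curvature $K\ge-1$? If moreover $n$ is odd, can one require $|K|\le1$?

In dimension four the answer is no. We show that the first part has a positive answer in dimensions six and seven, the first two in which it was open. We settle the second part in dimension five, and in dimension seven when $H_2(M)$ is torsion-free. The other cases remain open.

Our plan comes from the study of positive scalar curvature by Gromov–Lawson [GL] and Rosenberg–Stolz [RS]. One uses bordism and surgeries of codimension $\ge3$ to pass from $M$ to a model, and one looks for models among bundles whose fibers can be shrunk. Rosenberg and Stolz reach the torsion classes with circle bundles, after stabilizing by products with a Bott manifold. Their conjecture thus splits into a stable part and a cancellation part. We also use circle bundles, but we stabilize by connected sums with products of spheres. In this setting the cancellation can be carried out as well.

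## 1. The problem of Paternain and Petean

The *minimal volume* $\operatorname{MinVol}(M)$ is the infimum of the volumes of metrics with $|K|\le1$ [Gr]. We write $\operatorname{Vol}_K(M)$ for the corresponding infimum over metrics with $K\ge-1$. The *minimal entropy* $h(M)$ is the infimum of the topological entropy of the geodesic flow over metrics of volume one. The standard way of making these invariants vanish is to shrink the orbits of local torus actions.

**1.1 Definition.** A *T-structure* on $M$ is a finite open cover $\{U_i\}$, with an action of a torus of positive dimension on each $U_i$, such that

1. the action has finite kernel on each component of $U_i$;
2. $U_i\cap U_j$ is invariant under both tori, and the two actions commute there.

It is *polarized* if each action is locally free and, on each intersection of some of the $U_i$, the orbits of the product of their tori have locally constant dimension.

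T-structures are special cases of the F-structures of Cheeger and Gromov, in which the tori may act on finite covers of the $U_i$.

**1.2 Theorem (Paternain–Petean [PP1, Thms. A, B], Cheeger–Gromov [CG]).** *If $M$ has an F-structure, then $h(M)=0$ and $\operatorname{Vol}_K(M)=0$. If $M$ has a polarized F-structure, then $\operatorname{MinVol}(M)=0$.*

In particular, for $n\ge3$ a manifold with an F-structure has non-negative Yamabe invariant. By a theorem of LeBrun [Le], this excludes complex surfaces of general type, many of which are simply connected. Petean [Pe] showed that the obstruction disappears for simply connected manifolds of dimension $\ge5$. This led to the following problem.

**1.3 Problem (Paternain–Petean [PP1, §1]).** *Does every closed simply connected manifold of dimension $n\ge5$ have an F-structure? Does it have a polarized one if $n$ is odd?*

Using the Smale–Barden classification, Paternain and Petean put a T-structure on every simply connected $5$-manifold [PP1, Thm. C]. They obtained polarized structures on the spin ones and on some others, and left the remaining $5$-manifolds as a question. In higher dimensions the results known to us concern special families. Examples are manifolds with circle actions and their connected sums, Kummer-type manifolds [PP2], and certain exotic smooth structures [To].

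**1.4 Main Theorem.** *Let $M$ be a closed simply connected manifold of dimension $n$.*

*(a) If $n=6$ or $n=7$, then $M$ has a T-structure. Hence $h(M)=\operatorname{Vol}_K(M)=0$.*

*(b) If $n=5$, then $M$ has a polarized T-structure. Hence $\operatorname{MinVol}(M)=0$.*

*(c) If $n=7$ and $H_2(M;\mathbb Z)$ is torsion-free, then $M$ has a polarized T-structure. Hence $\operatorname{MinVol}(M)=0$.*

For instance, a smooth hypersurface of degree $\ge5$ in $\mathbb{CP}^3$ does not collapse with curvature bounded below, whereas every smooth hypersurface in $\mathbb{CP}^4$ does. Part (a) is proved in §3, and parts (b) and (c) in §4.

## 2. Constructions of T-structures

By a *framed link* we mean a finite union of disjoint embedded spheres with trivialized normal bundles. The components may have different dimensions. If the circle acts on $N$, the *free part* $N_0$ is the open set of points with trivial isotropy group. Its complement is the *singular set*.

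Paternain and Petean treat surgery on spheres in special position with respect to the orbits [PP1, §5]. The spheres supplied by a bordism are arbitrary, and may meet an orbit many times. We deal with the multiple points as in a plumbing: near such an orbit, the rotations about the different sheets can be made to commute.

**2.1 Surgery Theorem.** *Let $N$ be a closed connected $n$-manifold with a non-trivial circle action. Let $L\subset N_0$ be a framed link whose components have codimension $\ge3$. Then the manifold $\widehat N$ obtained by surgery on $L$ has a T-structure.*

*Proof.* Let $\pi\colon N_0\to X=N_0/S^1$ be the projection, and let $\xi$ be the vector field generating the action. For a component of dimension $k$ put $c=n-k-1\ge2$. In the notation $L\times\mathbb R^c$, the number $c$ depends on the component. We write $D_\delta\subset \mathbb R^c$ for the open disc of radius $\delta$. To *rotate* $z\in\mathbb R^c$ means to rotate its first two coordinates.

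*Step 1: making the link transverse to the orbits.* We use Gromov's directed embedding theorem in the form [EM, Thm. 4.4.1]; compare the compression theorem of [RoS]. It says the following. Let $H$ be a submanifold of a manifold, let $P\subset H$ be a compact polyhedron of positive codimension, and let $G_t$ be a homotopy of the field of tangent planes of $H$. After a small isotopy of $P$ within $H$, some neighbourhood of $P$ in $H$ has an isotopy through embeddings whose tangent planes are as close as we please to $G_t$.

Let $(v_0,\dots,v_c)$ be the framing. The last $c$ vectors thicken $L$ to a hypersurface $H=L\times\mathbb R^c$ with normal field $v_0$. Since $\dim L<n-1$, the fields $v_0$ and $\xi$ are homotopic through nowhere zero sections of $TN|H$. Apply the theorem to their orthogonal hyperplanes, with $P=L$. We may then assume that the framed link is given by an embedding $\varphi\colon L\times\mathbb R^c\to N_0$ transverse to $\xi$, with $v_0=\pm\xi$. The sign does not affect the result of the surgery.

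The map $f=\pi\varphi\colon L\times\mathbb R^c\to X$ is a local diffeomorphism. After a small perturbation, the immersion $f|L$ is self-transverse.

*Step 2: coordinates at the multiple points.* This is the usual "good position" of an immersion (cf. [KS]). Let $X_j\subset X$ be the submanifold of points with exactly $j$ preimages in $L$. Near $y\in X_j$, compose the $j$ local inverses of $f$ with the projection to $\mathbb R^c$. This gives functions $z_1,\dots,z_j$, which together form a submersion with zero set $X_j$. If $R_j$ is a smooth retraction of a neighbourhood onto $X_j$, then $(R_j,z_1,\dots,z_j)$ is a local diffeomorphism at $y$. We call it a *product chart*.

We choose the $R_j$ by descending induction on $j$, subject to one requirement. In a product chart about a point of $X_l$, $l>j$, the germ of $R_j$ at a nearby point of $X_j$ should be the coordinate projection that kills the $j$ functions $z_i$ vanishing at that point.

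Suppose this holds for all indices greater than $j$. Then the product charts about points of $\bigcup_{l>j}X_l$ prescribe the same germs. They therefore define $R_j$ along the part of $X_j$ near this compact set. We extend $R_j$ along the rest of $X_j$ by patching it with any retraction: embed $X_j$ in a Euclidean space, use a partition of unity, and project back to $X_j$.

Near the $i$-th preimage of $y$, setting $z_i=0$ in the product chart defines a local retraction of $L\times\mathbb R^c$ onto $L$. By the requirement just imposed, these germs fit together to a retraction $r$ of a neighbourhood of $L$. We use $(r,z)$ as new product coordinates $(x,z)$ on that neighbourhood. The framing is unchanged, because $z$ is.

For small $\delta>0$, call the preimages $(x,z)\in L\times D_{4\delta}$ of a point $y\in X$ the *sheets* at $y$. By compactness of $L$, all sheets at $y$ are visible in a single product chart. Varying $z\in D_{4\delta}$ in $f(x,z)$, with $x$ fixed, changes the corresponding coordinate $z_i$ and no other. Thus operations on the $z$-coordinates of different sheets commute.

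*Step 3: adjusting the circle bundle.* Choose a smooth function $\beta\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,2\delta]$ and $1$ on $[3\delta,\infty)$. Let $q\colon X\to X$ replace $z$ by $\beta(|z|)z$ on every sheet. This map is smooth, and it is homotopic to the identity by a homotopy which moves points by $O(\delta)$. There is a smooth map $q_L\colon L\to L$, also $O(\delta)$-close to the identity, with
$$
q(f(x,z))=f(q_L(x),0)\qquad\text{for }|z|\le2\delta .
$$
Parallel transport along the homotopy identifies the circle bundle $N_0$ with
$$
q^*N_0=\{(y,p)\in X\times N_0 : q(y)=\pi(p)\}.
$$
In these terms define
$$
\Psi(x,t,z)=\bigl(f(x,z),\ e^{it}\varphi(q_L(x),0)\bigr).
$$
The maps $\Psi(\cdot,0,\cdot)$ and $\varphi$ both lift $f$, and they differ by a phase of size $O(\delta)$. Interpolating the phase linearly joins them through lifts of $f$, all of which are immersions transverse to $\xi$.

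For small $\delta$ these lifts are injective on $L$. Indeed, the pairs of distinct points of $L$ with the same image under $f$ form a compact set, and $\varphi$ separates each such pair. So we have an isotopy of framed links. We may therefore assume that $L$, with its framed tubular neighbourhood, is given by $\Psi$ on $\{t^2+|z|^2<\varepsilon^2\}$, for some $\varepsilon<\delta$.

*Step 4: the circle actions.* For $y\in X$ list the numbers $\min(|z|,\delta)$, taken over the sheets at $y$, in increasing order. Continue the list with the value $\delta$. This gives continuous functions $\rho_1\le\rho_2\le\cdots$, of which all but finitely many are identically $\delta$. We pull them back to $N_0$ and extend them to $N$ by $\delta$.

On the open set $V_j=\{\rho_j<\rho_{j+1}\}$, the set of the $j$ sheets with smallest $|z|$ is well defined. Let the circle act on $V_j$ by rotating $z$ simultaneously on these $j$ sheets, leaving $p$ fixed. This makes sense because such rotations preserve $q(y)$. Call the action $\tau_j$. The $\tau_j$ preserve all the $\rho_i$, and they commute with each other and with the original action.

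A rotation on a sheet with $|z|<\delta$ carries $\Psi(x,t,z)$ to a point $\Psi(x',t,z')$ with $q_L(x')=q_L(x)$ and $|z'|=|z|$. Hence each $\tau_j$ preserves $L$ and its tubular neighbourhood, where it is defined.

Now $\widehat N=(N\setminus L)\cup U_\infty$. Here $U_\infty$ has a component $D^{k+1}_\varepsilon\times S^c$ for each component $S^k$ of $L$, and $(sx,\omega)$ is identified with $\Psi(x,s\omega)$ for $0<s<\varepsilon$. We cover $\widehat N$ by

- $U_0=\{\rho_1>\varepsilon\}$, with the original action;
- $U_j=V_j\setminus L$ for $j\ge1$, with the action $\tau_j$;
- $U_\infty$, with the action which rotates the $z$-component of $\omega\in S^c\subset\mathbb R\times\mathbb R^c$.

These sets do cover $\widehat N$, since a point with $\rho_1<\delta$ lies in some $V_j$. All the actions have nowhere dense fixed sets. The sets $U_0$ and $U_\infty$ are disjoint. On $U_\infty\cap U_j$ the last action rotates one sheet and fixes $p$, so it preserves the $\rho_i$ and commutes with $\tau_j$. The remaining conditions of 1.1 were checked above. ∎

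The theorem has no hypothesis on the fundamental group. Here is an immediate application.

**2.2 Corollary.** *The boundary of a Stein domain of complex dimension $m\ge3$ has a T-structure.*

*Proof.* By Giroux–Pardon [GP], the domain is diffeomorphic to the total space of a Lefschetz fibration over $D^2$, with some fiber $F$. Its boundary is obtained from $\partial(F\times D^2)$ by surgery on $(m-1)$-spheres in distinct fibers over $\partial D^2$. These have codimension $m$, and they lie in the free part for the rotation of $D^2$. ∎

Unlike the surgery theorem for scalar curvature, Theorem 2.1 cannot simply be iterated, because $\widehat N$ need not have a circle action. All surgeries have to be done at once. To make this possible we enlarge the model first. The next construction is a form of the suspension operation studied in [Du].

**2.3 Stabilization Lemma.** *Let $N$ be a closed manifold of dimension $n=6$ or $7$, with a circle action whose free part is non-empty and simply connected. Then*
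$$
N\,\#\,(S^3\times S^{n-3})\,\#\,(S^4\times S^{n-4})
$$
*has a circle action with the same singular set. The connected sum is formed in a ball in the free part.*

*Proof.* Take an invariant neighbourhood $S^1\times D^{n-1}$ of a free orbit. The orbit is null-homotopic in $N_0$, so it is an unknotted circle in a ball in $N_0$. We can therefore write $N=N\#S^n$, where
$$
S^n=(S^1\times D^{n-1})\cup_\gamma(D^2\times S^{n-2}).
$$
As $\pi_1SO(n-1)=\mathbb Z/2$, we may take $\gamma$ to be the identity or $(\theta,v)\mapsto(\theta,R_\theta v)$, with $R_\theta$ the rotation of one coordinate plane.

Let $Y_0$ be $S^3\times S^{n-4}$ minus an open disc. Replace $S^1\times D^{n-1}$ by $S^1\times Y_0$, with the circle acting on the first factor. The rotations $R_\theta$ extend over $Y_0$, by rotating $S^3$ about a great circle. So in both cases the summand $S^n$ is replaced by $\partial(D^2\times Y_0)$. Finally, $D^2\times Y_0$ is the boundary connected sum of $S^3\times D^{n-2}$ and $S^{n-4}\times D^5$. ∎

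## 3. Dimensions six and seven

We use general position, the Whitney trick, and surgery below the middle dimension without further comment [Mi], [Kr]. We also need Smale's theorem on minimal handle decompositions, in the following form.

**3.1 Theorem (Smale [Sm]).** *Let $C$ be a bordism of dimension $\ge6$ from $N$ to $M$, with $C$, $N$ and $M$ simply connected. If $H_*(C,N)$ is free, then $C$ is obtained from $N\times I$ by attaching exactly $\operatorname{rank}H_i(C,N)$ handles of index $i$, for each $i$.*

In this section $n=6$ or $7$. We first describe an $(n+1)$-manifold $V$ whose boundary $Q$ serves as the model, together with a circle action on $Q$. Its singular set is denoted by $\Phi$.

In the spin case let $V=D^{n+1}$. On $Q=S^7$ we use the Hopf action, and on $Q=S^6$ the suspension of the Hopf action on $S^5$. Thus $\Phi$ is empty or consists of two points.

In the non-spin case we start from the Wu manifold $SU(3)/SO(3)$, regarded as the set of symmetric matrices in $SU(3)$. It is simply connected and not spin, with $H_2=\mathbb Z/2$ and $H_3=H_4=0$. Let $SO(2)\subset SO(3)$ act on it by conjugation. A matrix commutes with some non-trivial element of $SO(2)$ exactly when it is block diagonal. So the singular set is
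$$
\Lambda=U(2)/O(2)=(S^1\times S^2)/\pm1,
$$
a connected non-orientable $3$-manifold.

Removing a small invariant open ball about the identity matrix leaves a manifold $P\simeq S^2\cup_2e^3$, with singular set $\Lambda_0$. Put $V=P\times D^{n-4}$, and let the circle also rotate the first two coordinates of the disc. Then $Q=\partial V$ is simply connected and
$$
\Phi=\partial(\Lambda_0\times D^{n-6}).
$$

**3.2 Observation.** *If $n=6$, then $\dim\Phi\le2$. If $n=7$, then $\Phi$ is either empty or a connected non-orientable $3$-manifold with $[\Phi]=0$ in $H_3(Q;\mathbb Z/2)$.*

*Proof.* Only the last assertion needs an argument. The manifold $\Phi$ bounds in $V$. The map $H_3(Q;\mathbb Z/2)\to H_3(V;\mathbb Z/2)$ is injective, since $H_4(V,Q;\mathbb Z/2)\cong H^4(V;\mathbb Z/2)=0$. ∎

Wall [Wa] described the simply connected spin $6$-manifolds with torsion-free homology in terms of framed links in $S^6$. The next result extends this kind of description. The summands $S^3\times S^{n-3}$ are there to absorb torsion.

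**3.3 Bordism Theorem.** *Let $M$ be simply connected of dimension $n=6$ or $7$. Let $Q$ be the spin model if $M$ is spin, and the non-spin model otherwise. Then, for some $k$, the manifold $M$ is obtained from $Q\,\#\,k(S^3\times S^{n-3})$ by surgery on a framed link with components of dimensions $n-4$ and $n-3$.*

*Proof.* Let $B=BSpin$ if $M$ is spin, and $B=BSO$ otherwise. The spin and oriented bordism groups vanish in dimensions $6$ and $7$. So $M=\partial W$, where $W$ is spin or oriented respectively. By surgery in the interior we make the classifying map $W\to B$ $3$-connected if $n=6$, and $4$-connected if $n=7$. Then $W$ is simply connected and $\pi_2W\cong\pi_2B$. If $n=7$ we also have $\pi_3W=0$, and therefore $H_3(W)=0$.

*First we embed $V$ in the interior of $W$, inducing an isomorphism on $\pi_2$.* This is trivial in the spin case. Otherwise there is a map $V\simeq S^2\cup_2e^3\to W$ inducing such an isomorphism, and it respects $w_2$. Oriented vector bundles of rank $n+1$ over a $3$-complex are classified by $w_2$. So the map is covered by an isomorphism of tangent bundles, and by Smale–Hirsch theory it is homotopic to an immersion.

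The manifold $V$ has a handle decomposition with handles of index $0,2,3$ [Sm]. Since $n+1\ge7$, a generic immersion embeds its $3$-dimensional spine. It then embeds a neighbourhood of the spine, into which we shrink $V$.

*Next we show that the torsion elements of $H_{n-3}(W)$ are spherical.* For $n=6$, the Hurewicz map onto $H_3$ of a simply connected space is surjective. For $n=7$ we use Whitehead's exact sequence [Wh]
$$
\pi_4(W)\longrightarrow H_4(W)\overset{b}{\longrightarrow}\Gamma(\pi_2W).
$$
In the spin case the last group is zero. In the non-spin case it is $\Gamma(\mathbb Z/2)=H_4(K(\mathbb Z/2,2))=\mathbb Z/4$, and up to sign $b$ is evaluation of the Pontrjagin square $\mathcal P(w_2)$. It suffices to show that $\mathcal P(w_2)$ is the reduction of an integral class. Wu's formula [Th] gives
$$
\mathcal P(w_2)=(p_1\bmod 4)+\iota_*w_4,
$$
where $\iota\colon\mathbb Z/2\to\mathbb Z/4$ is the inclusion. So it is enough to lift $w_4$ to an integral class.

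We have $w_4=v_4+w_2^2$, where $v_4$ is the Wu class, and $w_2^2$ is the reduction of $p_1$. The class $v_4$ vanishes on the $7$-manifold $M$ for reasons of dimension. Hence it comes from $H^4(W,M;\mathbb Z/2)$. Every element of this group lifts to an integral class, because $H^5(W,M;\mathbb Z)\cong H_3(W)=0$. This proves the claim.

*Now we enlarge $V$.* Represent a set of $k$ generators of the torsion of $H_{n-3}(W)$ by spheres. By general position they miss the spine of $V$, so we may put them in the simply connected manifold $W\setminus V$.

These spheres can be taken to be disjoint and embedded, with trivial normal bundles. For $n=6$ this follows from general position and $\pi_2SO(4)=0$. For $n=7$ the intersection numbers of torsion classes vanish, so the Whitney trick applies. The normal bundles are then trivial, since an oriented $4$-plane bundle over $S^4$ is determined by its Euler and Pontrjagin numbers, and both vanish on torsion classes.

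Joining tubular neighbourhoods of these spheres to $V$ along arcs gives
$$
V'=V\,\natural\,k(S^{n-3}\times D^4)\subset W,\qquad N:=\partial V'=Q\,\#\,k(S^3\times S^{n-3}).
$$

*Finally we decompose the bordism $C=W\setminus\operatorname{int}V'$ from $N$ to $M$.* The spine of $V'$ has codimension $\ge4$. So $C$ is simply connected and $\pi_2C\cong\pi_2W$. By excision, $H_i(C,N)=H_i(W,V')$. This group vanishes for $i<n-3$, and for $i=n-3$ it is $H_{n-3}(W)$ modulo torsion.

By the choice of $B$, the map $\pi_2M\to\pi_2C$ is onto. Hence
$$
H^i(C,N)\cong H_{n+1-i}(C,M)=0\qquad\text{for }i\ge n-1 .
$$
It follows that $H_*(C,N)$ is free, and concentrated in degrees $n-3$ and $n-2$.

By 3.1, $C$ has a decomposition with handles of these two indices only, in which the boundary operator is zero. In the simply connected middle level, the attaching $(n-3)$-spheres of the upper handles thus have intersection number zero with the belt $3$-spheres of the lower handles. The Whitney trick makes them disjoint. So all the handles can be attached to $N$ simultaneously. ∎

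*Proof of Theorem 1.4(a).* Take the link of 3.3. Away from it, form the connected sum with $k$ copies of $S^4\times S^{n-4}$. In each copy add the sphere $pt\times S^{n-4}$ to the link; surgery on this sphere removes the summand again. Thus $M$ is obtained from
$$
N'=Q\,\#\,k(S^3\times S^{n-3})\,\#\,k(S^4\times S^{n-4})
$$
by surgery on a framed link $L$ with components of codimension $3$ and $4$.

The set $\Phi$ has codimension $\ge4$, so its complement in $Q$ is simply connected. Applying 2.3 $k$ times gives a circle action on $N'$ with singular set $\Phi$. By the Surgery Theorem, it remains to move $L$ off $\Phi$ by an isotopy.

By 3.2, general position does this unless $n=7$ and $M$ is not spin. In that case the $3$-spheres of $L$ miss $\Phi$, and each $4$-sphere meets $\Phi$ transversally in an even number of points. Given two such points on one sphere, join them by an arc in the sphere and by an arc in $\Phi$. As $\Phi$ is connected and non-orientable, the second arc can be chosen so that the points have opposite signs for an orientation of $\Phi$ carried along it.

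The resulting circle bounds an embedded disc in $N'$, whose interior misses $L\cup\Phi$ by general position. The Whitney trick removes the two points. Repeating this moves $L$ into the free part. ∎

## 4. Polarized structures

The structures of §2 have fixed points, so they give no upper bound on the curvature. To obtain polarized structures we need better control of the projection of the link to the orbit space.

We begin with dimension five. By Barden's classification [Ba], a simply connected $5$-manifold is the connected sum of a spin manifold with at most one of the following:

- the Wu manifold;
- the non-trivial $S^3$-bundle over $S^2$;
- a manifold $X_j$, $j\ge1$, characterized by being simply connected and non-spin with $H_2=\mathbb Z/2^j\oplus\mathbb Z/2^j$.

Moreover, the torsion of $H_2$ always has the form $G\oplus G$ or $G\oplus G\oplus\mathbb Z/2$.

The simply connected spin $5$-manifolds and the first two manifolds in the list have polarized T-structures [PP1, Thm. C]. In odd dimensions, a connected sum of manifolds with polarized T-structures has one too, by a theorem of Gromov and Soma (see [Gr], [PP1, §5]). So Theorem 1.4(b) follows from the next proposition. A single action would not do here: Kollár [Ko] showed that for $j\ge2$ there is no fixed point free circle action on $X_j$.

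**4.1 Proposition.** *Each $X_j$ has a polarized T-structure.*

*Proof.* Put $k=2^j$. Give $\mathbb{CP}^2$ the semifree circle action which fixes a point and a line. Let $Y$ be the equivariant connected sum of $k$ copies, formed at points of the fixed lines. Let $e_1,\dots,e_k$ be the standard basis of $H_2(Y)$. The orbit space of $Y$ is a $3$-ball. Its boundary is a fixed sphere $\Sigma$ of class $\sum e_i$, and its interior contains the $k$ isolated fixed points $p_1,\dots,p_k$.

Choose an embedded arc in the interior which runs through $p_1,\dots,p_k$ in order and is straight near these points. The preimage of the segment from $p_i$ to $p_{i+1}$ is an invariant sphere $S_i$. The class $e_l$ is represented by the preimage of an arc from $p_l$ to the boundary. So $S_i\cdot e_l=\pm1$ for $l=i,i+1$, and $S_i\cdot e_l=0$ otherwise. Since $S_i$ misses $\Sigma$, its class is $\pm(e_i-e_{i+1})$.

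Let $U$ be the disjoint union of an invariant compact regular neighbourhood of $\bigcup S_i$ and a normal disc bundle of $\Sigma$. We define a circle action $b$ on $U$. On the first piece it is the given action. On the second it rotates $\Sigma$ with speed one, and has weights $k/2$ and $-k/2$ on the normal planes at the poles. This is possible because $\Sigma\cdot\Sigma=k$. The action $b$ has only isolated fixed points.

Each of our $k$ spheres now rotates with speed one, and its normal bundle $\nu$ has weights $d,-d$ at the poles. Here $d=1$ for $S_i$ and $d=k/2$ for $\Sigma$. An equivariant oriented plane bundle over the rotating sphere is determined by these weights. Hence $\nu$ is the pull-back of $TS^2$ under an equivariant map to the sphere rotating with speed $d$. It follows that $\nu\oplus\mathbb R$ is equivariantly a product $S^2\times\mathbb R^3$, with $\mathbb R^3$ rotating with speed $d$.

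Form $Y\#\mathbb{CP}^2$ away from $U$. Let $N$ be the circle bundle over it whose Euler class generates $H^2$ of the new summand. Then $N$ is simply connected, $H_2(N)=H_2(Y)$, and $w_2(e_i)\ne0$.

Over $U$ the bundle is $U\times S^1$, and $b$ acts on the first factor. Lift the $k$ spheres to distinct constant heights in $S^1$. They become disjoint and $b$-invariant, with normal bundles $\nu\oplus\mathbb R$. We can therefore do $b$-equivariant surgery on them. This changes $U\times S^1$ into a manifold $Z$, and $N$ into a manifold $\widehat N$.

The fixed set of $b$ in $Z$ is a union of circles in the interior. Each has an invariant neighbourhood $S^1\times D^4$, with $b$ acting linearly on $D^4$. We use

- the principal action on the complement of $Z$ together with a collar of $\partial Z$;
- the action $b$ on the interior of $Z$ minus the fixed circles;
- rotation of the factor $S^1$ on thin neighbourhoods of the fixed circles.

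At most two of these sets meet at any point, and there the two circles generate a locally free torus action. This is a polarized T-structure.

It remains to identify $\widehat N$. It is simply connected. It is not spin, since $e_1$ is represented by a sphere missing the link. The classes of our spheres span a subgroup of $H_2(N)=\mathbb Z^k$ with quotient $\mathbb Z/k$. By Poincaré duality, the map $H_3(N)\to\mathbb Z^k$ given by intersection with the spheres also has cokernel $\mathbb Z/k$. This cokernel is the subgroup generated by the meridians in $H_2$ of the link complement. We get an exact sequence
$$
0\to\mathbb Z/k\to H_2(\widehat N)\to\mathbb Z/k\to0 .
$$
The order of $H_2(\widehat N)$ is a square, so this group has the form $G\oplus G$. It has two generators, so $G=\mathbb Z/k$. Thus $\widehat N=X_j$. ∎

We turn to dimension seven, where we can exploit the group structure of $S^3$.

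**4.2 Lemma.** *Let $\pi\colon N^7\to X^6$ be a principal circle bundle over a closed manifold. Let $L\subset N$ be a link of $3$-spheres such that $\pi|L$ is an embedding. Then surgery on $L$, with any framing, gives a manifold with a polarized T-structure.*

*Proof.* Since $\pi_2SO(3)=0$, the components of $L$ have disjoint invariant neighbourhoods $S^3\times(S^1\times D^3)$, in which they appear as $S^3\times pt$. The surgery removes $S^3\times D^4$ and glues in $D^4\times S^3$. By the standard description of $\pi_3SO(4)$, the gluing map can be taken to be
$$
\gamma(x,v)=(x,\,x^s v x^t),\qquad s,t\in\mathbb Z,
$$
where $x,v$ are unit quaternions.

Call two free circle actions on $S^3\times S^3$ *adjacent* if they commute and define a free action of $T^2$. Call them *equivalent* if they are joined by a chain of adjacent actions. Let $\ell_i$ and $r_i$ denote left and right multiplication by unit complex numbers on the $i$-th factor. Both $\ell_2$ and $r_2$ are adjacent to $\ell_1$.

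The diffeomorphism $(x,v)\mapsto(x,xv)$ commutes with $r_2$, and $(x,v)\mapsto(x,vx)$ commutes with $\ell_2$. So both preserve the equivalence class of $\ell_1$, and hence so does $\gamma$. In particular $\gamma\ell_2\gamma^{-1}$ is equivalent to $\ell_1$.

Use the principal action away from the link, and $\ell_1$ on $S^3\times((S^1\times D^3)\setminus D^4)$. These overlap in a collar of $S^3\times S^1\times S^2$. Use $\ell_2$ on $D^4\times S^3$. Between the last two pieces insert $S^3\times S^3\times I$, and put the actions of a chain from $\ell_1$ to $\gamma\ell_2\gamma^{-1}$ on successive overlapping slabs. All the actions are free, and on each overlap they define a free action of $T^2$. ∎

**4.3 Lemma.** *Let $\pi\colon N^7\to X^6$ be a principal circle bundle, with $N$ closed and simply connected and $H_3(X)=0$. Then every link of $3$-spheres in $N$ is isotopic to one on which $\pi$ is an embedding.*

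*Proof.* We treat one component at a time. Suppose $\pi$ embeds a sublink $L'$, and let $S$ be a further component. Put $X'=X\setminus\pi(L')$ and $N'=\pi^{-1}X'$. The spaces $X'$, $N'$ and $N\setminus L'$ are simply connected.

We claim that $\pi_3N'\to\pi_3(N\setminus L')$ is onto. By the homotopy sequences of the two pairs, it suffices to show that the maps
$$
\pi_3N'\to\pi_3N\qquad\text{and}\qquad\pi_4(N,N')\to\pi_4(N,N\setminus L')
$$
are onto.

The first is the same as $\pi_3X'\to\pi_3X$. It is onto because $\pi_3X\to\pi_3(X,X')\cong H_3(X,X')$ factors through $H_3(X)=0$.

For the second, note that $(N,N')$ is $2$-connected and $N'$ is simply connected. So $\pi_4(N,N')\to H_4(N,N')$ is onto, by the Blakers–Massey and Hurewicz theorems. The group $\pi_4(N,N\setminus L')\cong H_4(N,N\setminus L')$ is free, and its elements are determined by their intersection numbers with the components of $L'$. The preimage of a normal $3$-disc of a component of $\pi(L')$ is a cycle in $(N,N')$ which meets $L'$ in exactly one point, transversally. This proves the claim.

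By Whitney's theorem, every element of $\pi_3X'\cong\pi_3N'$ is represented by an embedded sphere in the simply connected $6$-manifold $X'$. Thus $S$ is homotopic in $N\setminus L'$ to a lift of such a sphere. Homotopic embeddings of $S^3$ in a simply connected $7$-manifold are isotopic [Ha]. We extend the isotopy to an ambient one fixing $L'$, and pass to the next component. ∎

*Proof of Theorem 1.4(c).* Choose a basis $x_1,\dots,x_r$ of $H^2(M;\mathbb Z)$ such that $w_2(M)$ is the reduction of $w$, where $w=0$ or $w=x_1$. Let $\lambda$ be the complex line bundle over $BT^r$ with Chern class $w$. We consider manifolds with a map to $BT^r$ and a spin structure on the sum of the tangent bundle and the pull-back of $\lambda$. Such structures are classified by a space $B\simeq BT^r\times BSpin$, and $\pi_3B=0$.

The corresponding bordism group $\Omega_7(B)$ vanishes. This is a standard computation, which we recall. In the Atiyah–Hirzebruch spectral sequence, the only possibly non-zero term of total degree $7$ is $E^2_{6,1}=H_6(BT^r;\mathbb Z/2)$. The differentials
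$$
H_8(BT^r;\mathbb Z)\to H_6(BT^r;\mathbb Z/2)\to H_4(BT^r;\mathbb Z/2)
$$
are dual to $Sq^2+w$, the first after reduction mod $2$ [Te]. The complex $(\mathbb Z/2[x_1,\dots,x_r],\,Sq^2+w)$ is a tensor product of complexes in one variable, with differential $x^i\mapsto ix^{i+1}$ or $x^i\mapsto(i+1)x^{i+1}$. It is therefore exact in positive degrees, and $E^3_{6,1}=0$.

Let $X$ be the connected sum of $\mathbb{CP}^3$ and $r$ linear $S^4$-bundles over $S^2$. We take all these bundles trivial, except that the first is non-trivial if $w\ne0$. Then $H_3(X)=0$. Let $N\to X$ be the circle bundle whose Euler class is the generator of $H^2(\mathbb{CP}^3)$. It is simply connected. Both $N$ and $M$ have $B$-structures inducing isomorphisms on $\pi_2$.

Choose a $B$-bordism $C$ from $N$ to $M$, and make $C\to B$ $4$-connected by surgery. Since $\pi_3C=0$, both pairs $(C,N)$ and $(C,M)$ are $3$-connected. By duality, $H_*(C,N)$ is free and concentrated in degree $4$. So by 3.1, $M$ is obtained from $N$ by surgery on a framed link of $3$-spheres. Now apply 4.3 and 4.2. ∎

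When $H_2(M)$ has torsion, the group $\Omega_7(B)$ need not vanish. The link of Theorem 3.3 then contains $4$-spheres, and we do not know how to polarize the resulting structure along their multiple points.

In dimension eight there is a different obstacle. Suppose that in Theorem 2.1 the manifold $\widehat N$ is spin. Then so is $N$, because the link has codimension $\ge3$. By the Atiyah–Hirzebruch theorem [AH] and bordism invariance, $\hat A(\widehat N)=\hat A(N)=0$. Thus the Surgery Theorem never produces a Bott manifold, although some Bott manifolds do have F-structures [PP2]. A solution of Problem 1.3 for $n=8$ along these lines will need a surgery theorem for structures with more than one circle.
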